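\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, times}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\gm}[1]{{\mathbf G}_m^{\wedge #1}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cay}{\operatorname{cay}}
\newcommand{\g}{\mathfrak g}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\newtheorem{questionintro}[thmintro]{Question}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{remark}
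\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Polynomial maps of real spheres away from the prime $2$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wood showed in 1968 that every real polynomial map $S^n\to S^m$ is constant if the interval $(m,n]$ contains a power of $2$. We prove that this is the only obstruction at odd primes: for all other $n>m$, every element of odd order in $\pi_n(S^m)$ has a real polynomial representative. The proof converts the complex representatives supplied by $\aone$-homotopy theory into real ones, by means of a strong approximation theorem for compact orthogonal groups over the coordinate ring of a sphere.
\end{abstract}

\section{Introduction}
Let $S^n$ be the real affine variety with equation $\sum_{i=0}^n x_i^2=1$; we use the same symbol for its space of real points. Call an element of $\pi_n(S^m)$ {\em polynomial} if it is represented by a morphism of these varieties, that is, by $m+1$ real polynomials whose squares add up to $1$ on $S^n$. Using the theory of sums of squares, R.~Wood proved that every such morphism is constant if $m<2^k\le n$ for some $k$ \cite[Theorem 2]{Wood68}. What remains of his representation problem is the following.

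\begin{questionintro}
\label{q:wood}
Suppose $(m,n]$ contains no power of $2$. Is every element of $\pi_n(S^m)$ polynomial?
\end{questionintro}

For $n=m$ the answer is yes. Wood treated odd spheres, Turiel realized the odd degrees on even spheres \cite{Turiel}, and the even degrees were realized only recently by Qian and Tang \cite{QT}. For $n>m$, the classical examples are built from Hopf constructions, and even the existence of a non-constant map is a serious issue; see \cite{CL} for a discussion. Baum's results on quadratic maps \cite{Baum} concern stable classes and do not address a prescribed pair $(m,n)$. The difficulty is that the equation $|f|^2=1$ is heavily overdetermined: for $f$ of large degree it imposes about $2^n/(m+1)$ conditions per coefficient.

More is known if one relaxes the problem, either by allowing denominators without real zeros \cite{BK} or by passing to the complex quadrics $S^n_\cplx$, as Wood later proposed \cite{Wood93}. Asok, Fasel and Hopkins used $p$-local $\aone$-homotopy theory to represent the classes $\alpha_1$ and $\alpha_1^2$ by morphisms of complex quadrics \cite{AFH}, and Asok, Bachmann and Hopkins have since obtained complex representatives for all classes \cite[Theorem 3]{ABH26}. These morphisms need not preserve real points, and by Wood's theorem they often cannot. Here we return to the real problem and answer Question~\ref{q:wood} at all odd primes.

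\begin{thmintro}[See Theorem~\ref{thm:main}]
\label{intro:main}
Suppose $n>m\ge1$ and $(m,n]$ contains no power of $2$. Then every element of odd order in $\pi_n(S^m)$ is polynomial. More generally, if $\alpha\in\pi_n(S^m)$ is arbitrary, then $2^j\alpha$ is polynomial for all sufficiently large $j$.
\end{thmintro}

Together with Wood's theorem, this determines the dimensions in which each stable class of odd order can be represented.

\begin{corintro}
\label{intro:stable}
A non-zero element of odd order in the $j$-th stable stem is represented by a real polynomial map $S^{m+j}\to S^m$ if and only if $(m,m+j]$ contains no power of $2$. The smallest such $m$ is the smallest power of $2$ exceeding $j$.
\end{corintro}

For example, the class $\beta_1$ at the prime $3$ is represented by a polynomial map $S^{26}\to S^{16}$, and $\alpha_1$ at the prime $17$ by a polynomial map $S^{63}\to S^{32}$. Behind these statements is a general mechanism for passing from complex to real coefficients.

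\begin{thmintro}[See Theorem~\ref{thm:norm}]
\label{intro:norm}
Let $N$ be a power of $2$, let $m$ be odd with $N<m<2N-1$, and let $X$ be a product of spheres of dimensions between $1$ and $2N-1$. If a map $X\to S^m$ is represented by a morphism $X_\cplx\to S^m_\cplx$, then for all large $j$ its composite with a self-map of $S^m$ of degree $2^j$ is represented by a real polynomial map.
\end{thmintro}

\begin{remintro}
The proof of Theorem~\ref{intro:norm} uses no motivic homotopy theory. To deduce Theorem~\ref{intro:main} we need complex representatives, which we take from \cite[Theorem 3]{ABH26}. The proof of that result is only outlined in \cite{ABH26}; Remark~\ref{rem:freudenthal} explains how to avoid it when $m$ is not a power of $2$. Our method says nothing about $2$-primary torsion, and we do not settle that part of Question~\ref{q:wood}.
\end{remintro}

\subsubsection*{Outline of the method}
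Write a complex representative as $a+ib$, so that $|a|^2-|b|^2=1$ and $\langle a,b\rangle=0$. Let $\rho_v$ denote the reflection in $v$. The rotation $(\rho_a\rho_{e_1})^{2^j}$ carries the desired homotopy class, but has poles along the hypersurface $|a|^2=0$, which has no real points. The rotation $(\rho_b\rho_{e_1})^{2^j}$ is regular there. We show that the two are $\aone$-homotopic on a punctured formal neighborhood of the hypersurface when $j$ is large (this comes from Theorem~\ref{thm:nilpotent}), and that poles of this kind can be removed without changing the real homotopy class (Theorem~\ref{thm:poles}). The removal rests on Section~\ref{ss:congruence}, where we show that polynomial maps to $\SO_r$, although overdetermined, can be made trivial along an arbitrary hypersurface.

Several ideas are borrowed. Qian and Tang cancel the denominator of a reflection by applying it to a map that is constant along the polar divisor, and identities such as \eqref{eqn:pell} appear in \cite{QT}. Theorem~\ref{thm:poles} follows the pattern of the classical proofs of strong approximation, e.g., \cite{Prasad}, combined with Quillen patching \cite{Quillen}. Theorem~\ref{thm:nilpotent} is modeled on Bak's nilpotence theorem for unstable $K_1$ \cite{Bak}, with the addition of a Steinberg relation in the spirit of Hu and Kriz \cite{HK}.

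\subsubsection*{Conventions}
Rings of coefficients are commutative $\R$-algebras. We write $\langle\,,\rangle$ for the standard bilinear form and $|v|^2=\langle v,v\rangle$; the reflection $\rho_v$ is defined when $|v|^2$ is a unit. Throughout, $r\ge5$ and $G=\SO_r$ is the special orthogonal group of this form. Its real Lie algebra $\g$ is absolutely simple, and $\cay(\xi)=(1+\xi)(1-\xi)^{-1}$ is the Cayley transform. We put $G(R,I)=\ker(G(R)\to G(R/I))$. Commutators $[g,h]=ghg^{-1}h^{-1}$ are estimated by means of the identity
\begin{equation}
\label{eqn:comm}
[g,h]-1=\bigl((g-1)(h-1)-(h-1)(g-1)\bigr)\,g^th^t .
\end{equation}
If $R$ is reduced, then $fR\to R_f$ is injective. Hence an element $g\in G(R_f)$ for which the entries of $g-1$ come from $fR$ lifts uniquely to $G(R,f)$.

We set $\psi(x)=\rho_x\rho_{e_1}e_1$. This unit vector is homogeneous of degree $0$ in $x$, with denominator $|x|^2$. On an odd-dimensional sphere $\psi$ has degree $2$. It therefore induces multiplication by $2$ on the odd torsion in homotopy, because the sphere is an $H$-space once $2$ is inverted. Finally, for $k\ge1$ we fix $Q_k\in\cplx[T]$ without real zeros such that, for real $T$,
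\begin{equation}
\label{eqn:pell}
T^{2k+1}+(1-T)|Q_k(T)|^2=1 .
\end{equation}
One may take $Q_k=\prod_{j=1}^k(1-\zeta^jT)$ with $\zeta=e^{2\pi i/(2k+1)}$.

\section{Proofs of the main results}
In what follows $X$ is a product of spheres of positive dimension and $A=\R[X]$ is its coordinate ring, a regular domain. We call $X$ {\em admissible} (for the given $r$) if each factor has a non-constant polynomial map to $S^k$ for some even $k$ with $2\le k<r$.

Suppose $s\in A$ has no real zeros and $I\subset A$ is an ideal. We write $G(A_s,I)^\circ$ for the set of $g\in G(A_s,IA_s)$ such that $g\colon X(\R)\to G(\R)$ is homotopic to the constant map $1$ relative to the real zero set of $I$. It is a normal subgroup of $G(A_s)$. The case $s=1$ defines $G(A,I)^\circ$.

\subsection{Congruence subgroups of compact orthogonal groups}
\label{ss:congruence}
Since $G(\R)$ is compact, $G(A)$ has no non-trivial unipotent elements, and it is not clear that its congruence subgroups are non-trivial. Our first goal is to show that they are in fact large.

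\subsubsection*{Maps that are trivial along a given hypersurface}
We use the following observation repeatedly.
\begin{equation}
\label{eqn:noncentral}
\text{If $g,h\in G(\cplx)$ are non-central, then so is $[g,chc^{-1}]$ for some $c\in G(\R)$.}
\end{equation}
Indeed, $G(\R)$ is Zariski dense in $G(\cplx)$. If the assertion failed, the image of $g$ in the simple group $G(\cplx)/\text{center}$ would commute with a non-trivial conjugacy class, hence with everything.

\begin{lem}
\label{lem:SW}
Let $B\subset A$ be a subalgebra that is stable under rotations of the factors of $X$. If $f\in A$ takes equal values at any two real points that $B$ does not separate, then $f\in B$.
\end{lem}

\begin{proof}
By the Stone--Weierstrass theorem, $f$ is a uniform limit of elements of $B$. The rotations form a compact group acting transitively, so the isotypic components of $A$ are finite-dimensional. The projection onto the sum of those occurring in $f$ is continuous for the uniform norm and preserves $B$. Thus $f$ lies in the closure of a finite-dimensional subspace of $B$.
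\end{proof}

\begin{prop}
\label{prop:congruence}
Assume $X$ is admissible. If $x\in X(\cplx)$ and $s\in A$ satisfy $s(x)\ne0$, then there is $h\in G(A,s)^\circ$ such that $h(x)$ is non-central.
\end{prop}

\begin{proof}
Let $\mathscr S$ be the set of $s\in A$ for which $G(A,s)$ contains an element that is non-central at $x$. Its elements do not vanish at $x$. It contains $1$ and is closed under passage to divisors; by \eqref{eqn:comm} and \eqref{eqn:noncentral} it is closed under products. Put $R=\mathscr S^{-1}A$, so that $\mathscr S=A\cap R^\times$. Call $a\in R$ {\em good} if $p(a)\in R^\times$ for every $p\in\R[T]$ with $p(a(x))\neq 0$. We will show that every element of $A$ is good.

{\em Step 1. If $f\in R$ and some $g\in G(R,f)$ is non-central at $x$, then $f\in R^\times$.} We may assume $f\in A$. Write $g=1+f\xi/d$ with $\xi\in\Mat_r(A)$ and $d\in\mathscr S$. By \eqref{eqn:noncentral} there is $h\in G(A,d^2)$ with $[g,h]$ non-central at $x$. By \eqref{eqn:comm}, $[g,h]\in G(A,f)$.

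{\em Step 2. Let $v,w\in R^r$ with $|v|^2,|w|^2\in R^\times$. If $v(x)$ and $w(x)$ are neither proportional nor orthogonal, then $\langle v,w\rangle\in R^\times$.} Reflections in orthogonal vectors commute, so $[\rho_v,\rho_w]\in G(R,\langle v,w\rangle)$. At $x$ this commutator is not $1$, because $\rho_v$ moves the line spanned by $w$. It is not $-1$, because it fixes the vectors orthogonal to $v$ and $w$. Now apply Step 1.

{\em Step 3. If $1+\varepsilon^2a^2\in R^\times$ for some $\varepsilon\in\R^\times$, then $a$ is good.} After scaling $a$ we may take $\varepsilon=1$, and it suffices to consider irreducible $p$. Put $v(T)=(1-T^2,2T,1+T^2)$, so that $|v(a)|^2=2(1+a^2)^2$ is a unit. There is a non-zero $w\in\R^3$ with $p(T)=\langle v(T),w\rangle$. If $w$ were proportional to $v(t)$, where $t=a(x)$, then $p$ would be proportional to $\langle v(T),v(t)\rangle=2(1+tT)^2$, which is impossible. So Step 2 applies.

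{\em Step 4. The good elements form a subalgebra.} Constants are good. Let $a,b$ be good and let $z$ be $a+b$ or $ab$. Choose $\varepsilon\in\R^\times$ with $1+\varepsilon^2z(x)^2\ne0$. We can write $1+\varepsilon^2z^2=\langle v,w\rangle$ with $v\in\R[a]^3$ and $w=(1,b,b^2)$. Replace $(v,w)$ by $(gv,(g^t)^{-1}w)$ for a general $g\in \mathrm{GL}_3(\R)$. Then $v(x)$ and $w(x)$ are non-isotropic and not proportional, since these are non-empty Zariski open conditions on $g$. The elements $|v|^2\in\R[a]$ and $|w|^2\in\R[b]$ are therefore units, and $z$ is good by Steps 2 and 3.

{\em Step 5. If $k$ is even and $2\le k<r$, the coordinates of any polynomial map $v\colon X\to S^k$ are good.} For a general unit vector $e\in\R^{k+1}$, the function $t=\langle v,e\rangle$ satisfies $t(x)\notin\{0,\pm1,\pm i\}$. Let $c$ be the rotation that fixes $e$ and acts on $e^\perp\cong\cplx^{k/2}$ through the angle $\pi/3$. Then $\langle v,cv\rangle=(1+t^2)/2$. If $cv(x)$ were proportional to $v(x)$, the two vectors would be equal since $t(x)\neq0$, which would force $t(x)=\pm1$. So $t$ is good by Steps 2 and 3. Such functions $t$ span the space of coordinates of $v$.

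{\em Step 6.} Let $S^n$ be a factor of $X$, and let $B\subset\R[S^n]$ be generated by the coordinates of all polynomial maps from $S^n$ to the spheres allowed in Step 5. It consists of good elements and is stable under rotations. If $n=1$, the inclusion $S^1\subset S^2$ shows that $B=\R[S^1]$. If $n\ge2$ and $B$ failed to separate two points at some distance strictly between $0$ and $\pi$, then by forming chains of such pairs it would separate no points, contrary to admissibility. By Lemma~\ref{lem:SW}, $B$ contains the squares of the coordinates of $S^n$. The coordinates themselves are then good by Step 3.

Thus every element of $A$ is good, and $s\in\mathscr S$. Let $h\in G(A,s)$ be non-central at $x$. For suitable $c\in G(\R)$ the same holds for $[h,c]$, and a path from $c$ to $1$ shows that $[h,c]\in G(A,s)^\circ$.
\end{proof}

\subsubsection*{Admissible spheres}
The preceding result applies to $S^{N-1}\subset S^N$, and this is enough to double the dimension of the source.

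\begin{prop}
\label{prop:nonconstant}
Let $N\ge4$ be a power of $2$. For $1\le n<2N$ there is a non-constant polynomial map $S^n\to S^N$. Consequently, a product of spheres of dimension less than $2N$ is admissible whenever $r>N$.
\end{prop}

\begin{proof}
By restricting to suitable great subspheres we may assume $n=2N-1$. Take $r=N+1$ and $A=\R[S^n]$, with coordinates $(x,y)\in\R^N\times\R^N$, and put $t=|x|^2$. By Pfister's theorem, a non-zero sum of $N$ squares in a field is a similarity factor of the standard form of rank $N$ \cite[Chapter X, \S1]{Lam}. Apply this to $t/x_1^2\in\R(x_2/x_1,\dots,x_N/x_1)$. We obtain a matrix $M(x)$ with $M^tM=t$ and a non-zero homogeneous polynomial $d(x)$ such that $dM$ has polynomial entries. Identify $\R^N$ with $\cplx^{N/2}$. By \eqref{eqn:pell},
\[
v_k=\bigl(1-2t^{2k+1},\;2t^kM(x)Q_k(t)y\bigr)
\]
is a unit vector, and $g_k=\rho_{v_k}\rho_{e_1}$ satisfies $g_k-1\in t^kd^{-2}\Mat_r(A)$. The important point is that the power of $d$ is independent of $k$.

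The homomorphism $\psi^*\colon\R[S^{N-1}]\to\R[x,t^{-1}]/(d^4)$ lands in the part of degree zero, a finitely generated algebra of dimension at most $N-2$. Hence its kernel contains some $s\ne0$. Choose a real point $(x_0,y_0)$ of $S^n$ at which $0<t<1$ and $d\cdot (s\circ\psi)\ne0$. Every $g_k$ is non-central there. Proposition~\ref{prop:congruence} provides $h\in G(\R[S^{N-1}],s)$ that is non-central at $\psi(x_0)$, and then $h\circ\psi-1\in d^4t^{-l}\Mat_r(A)$ for some $l\geq 0$.

Take $k=2l+1$. After conjugating $h$ by a constant, $[g_k,h\circ\psi]$ is non-central at $(x_0,y_0)$. By \eqref{eqn:comm} it lies in $G(A,t)$. It is therefore polynomial and non-constant, and so is one of its columns.
\end{proof}

\subsubsection*{Density}
For a non-zero $s\in A$, write $\widehat A$ for the $s$-adic completion of $A$.

\begin{prop}
\label{prop:dense}
Assume $X$ is admissible and $I+sA=A$. Then $G(A,I)^\circ\cap G(A,s)$ is dense in $G(\widehat A,s)$.
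\end{prop}

\begin{proof}
We first show that the ring $\mathscr B$ additively generated by $\Ad G(A)$ is all of $\End(\g)\otimes A$. By Burnside's theorem $\Ad G(\R)$ spans $\End(\g)$ over $\R$. Its tangent spaces span a non-zero two-sided ideal, hence everything. So for large $p$ the map $(c_1,\dots,c_p)\mapsto\sum\Ad c_i$ is somewhere a submersion. An additive subgroup with non-empty interior is the whole space, so $\End(\g)\subset\mathscr B$. It follows that $\mathscr B=\End(\g)\otimes B$ for a subalgebra $B\subset A$, which is stable under rotations. Given distinct real points $x,y$, apply Proposition~\ref{prop:congruence} to a function that vanishes at $y$ but not at $x$; this shows that $B$ separates them. So $B=A$ by Lemma~\ref{lem:SW}.

For $k\ge1$ let $L_k\subset\g\otimes A/s$ consist of the classes of those $\xi\in\Mat_r(A)$ with $1+s^k\xi\in G(A,I)^\circ$. The quotient $G(\widehat A,s^k)/G(\widehat A,s^{k+1})$ embeds in $\g\otimes A/s$ in the same way, so it suffices to show that $L_k$ is everything. Now $L_k$ is an additive subgroup stable under $\Ad G(A)$. By the first paragraph it equals $\g\otimes\mathfrak a$ for an ideal $\mathfrak a\subset A/s$. We must see that $\mathfrak a$ does not vanish at any $x\in X(\cplx)$ with $s(x)=0$.

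Fix $0\ne\xi_0\in\g$ and put $g=\cay(s^k\xi_0)$. Its denominator $d=\det(1-s^k\xi_0)$ lies in $1+sA$ and has no real zeros. Choose $a\in I\cap(1+sA)$. By Proposition~\ref{prop:congruence}, and after conjugating by a constant, there is $h\in G(A,ad^2)^\circ$ with $\Ad h(x)\,\xi_0\ne\xi_0$. Then $[g,h]\in G(A,I)^\circ$, and
\[
[g,h]\equiv1+2s^k(\xi_0-\Ad h\,\xi_0)\pmod{s^{k+1}}.
\]
This gives an element of $L_k$ that is non-zero at $x$.
\end{proof}

\subsection{Removing poles}
\label{ss:poles}
For a ring $R$, let $G(R)^+$ be the set of values $g(1)$, where $g\in G(R[\lambda])$ and $g(0)=1$. This is a normal subgroup of $\mathrm O_r(R)$. We show that poles lying in $G^+$ can be removed, and then study the quotient $G/G^+$.

\subsubsection*{Transvections}
For $u,v\in R^r$, let $u\wedge v$ be the operator $z\mapsto\langle v,z\rangle u-\langle u,z\rangle v$. If $|u|^2=\langle u,v\rangle=0$, then $(u\wedge v)^3=0$ and we put $T(u,v)=\exp(u\wedge v)\in G(R)^+$. We do not require $u$ to be unimodular. One has
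\[
T(u,v+v')=T(u,v)T(u,v'),\qquad gT(u,v)g^{-1}=T(gu,gv).
\]
A {\em frame} over $R$ is a decomposition $R^r=(Ru\oplus Ru')\perp V$, where $u,u'$ are isotropic, $\langle u,u'\rangle=1$, and $V$ contains a vector $w$ with $|w|^2\in R^\times$. Given a frame, let $E(R)\subset G(R)^+$ be generated by the $T(u,v)$ and $T(u',v)$ with $v\in V$. For $a\in R^\times$, let $\delta(a)$ multiply $u$ by $a$ and $u'$ by $a^{-1}$, and fix $V$.

\begin{lem}
\label{lem:frame}
Given a frame, $\delta(a^2)\in E(R)$ for all $a\in R^\times$. If $R$ is local, then $G(R)=\delta(R^\times)G(R)^+$.
\end{lem}

\begin{proof}
The adjoint representation gives a homomorphism $\mathrm{SL}_2\to\SO(Ru\oplus Ru'\oplus Rw)$. It sends elementary matrices into $E(R)$ and $\mathrm{diag}(a,a^{-1})$ to $\delta(a^2)$, which proves the first statement.

If $R$ is local, every element of $G(R)$ is a product of an even number of reflections $\rho_z$. Write $z=\alpha u+\beta u'+z'$ with $z'\in V$. If neither $\alpha$ nor $\beta$ is a unit, then $|z'|^2$ is a unit, and applying $T(u,z')$ makes $\alpha$ a unit. If $\beta$ is a unit, then $T(u,z'/\beta)$ moves $z$ into $Ru\oplus Ru'$, and symmetrically for $\alpha$. So modulo $G(R)^+$ all our reflections may be taken in this plane, where a product of two of them has the form $\delta(a)$.
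\end{proof}

\subsubsection*{Strong approximation}
We need two known results about a regular local $\R$-algebra $R$. First, a quadratic space over $R$ that is isotropic over the fraction field has a unimodular isotropic vector, and hence splits off a hyperbolic plane (Panin \cite{Panin}). Second, suppose $R^r$ splits off two hyperbolic planes, the first of which is used as a frame. Then every $g\in G(R[\lambda])$ with $g(0)=1$ lies in $E(R[\lambda])$. This is the case $G=\SO_r$ of Stavrova's theorem on $\aone$-invariance of unstable $K_1$ in isotropic rank at least $2$ \cite[Theorem 1.1]{Stavrova}.

Put $\Lambda=\widehat A[1/s]$. This is a regular ring, and $A=A_s\times_\Lambda\widehat A$. The subgroups $G(\widehat A,s^k)$ form a basis of open neighborhoods of $1$ in the topological group $G(\Lambda)$.

\begin{thm}
\label{thm:poles}
Assume $X$ is admissible, $s\in A$ has no real zeros, and $I+sA=A$. Suppose the standard form of rank $r$ has Witt index at least $2$ over the fraction field of each component of $\Lambda$. If $g\in G(A_s)$ maps into $G(\Lambda)^+G(\widehat A)$, then $g=\nu h$ with $\nu\in G(A_s,I)^\circ$ and $h\in G(A)$.
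\end{thm}

\begin{proof}
Let $\mathscr N\subset G(\Lambda)$ be the intersection of the closures of the groups $G(A_s,J)^\circ$, as $J$ runs over the ideals with $J+sA=A$. It suffices to prove that $G(\Lambda)^+\subset\mathscr N$. Indeed, $G(\widehat A)$ is open, so we can then find $\nu\in G(A_s,I)^\circ$ with $\nu^{-1}g\in G(\widehat A)$, and $\nu^{-1}g$ has entries in $A$.

By Proposition~\ref{prop:dense}, $\mathscr N$ contains $G(\widehat A,s)$. Its normalizer is therefore open, and hence closed. Let $\xi\in\g\otimes\Lambda$ be nilpotent and let $\xi'\in\g\otimes A_s$ be close to $\xi$. Then $d=\det(1-\xi')$ lies in $1+sA$ and has no real zeros. Conjugation by $\cay(\xi')^{\pm1}$ carries $G(A_s,Jd^2)^\circ$ into $G(A_s,J)^\circ$, so $\cay(\xi')$ normalizes $\mathscr N$. Passing to the limit, so does $\cay(\xi)$. In particular, if $\eta\in\g\otimes\Lambda$ and $\eta^3=0$, then $\exp(\eta)=\cay(\eta/2)$ normalizes $\mathscr N$.

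Call $(u,\eta,v)$ a {\em special triple} if $\eta$ is skew, $|u|^2=\langle u,v\rangle=0$, $\eta^3=0$ and $\eta u=0$. For a special triple over $\Lambda$ we claim that
\begin{equation}
\label{eqn:special}
T(u,\eta v)\in\mathscr N .
\end{equation}
For large $k$ we have $T(u,s^kv)\in\mathscr N$. Its conjugates by $\exp(\pm\tfrac12s^{-k}\eta)$ are
\[
T\bigl(u,\;s^kv\pm\tfrac12\eta v+\tfrac18s^{-k}\eta^2v\bigr),
\]
and the quotient of these two elements is $T(u,\eta v)$.

Now let $\gamma\in G(\Lambda[\lambda])$ with $\gamma(0)=1$, and let $\mathfrak m\subset\Lambda$ be a maximal ideal. By Panin's theorem, applied twice, $\Lambda_{\mathfrak m}^r$ is the orthogonal sum of hyperbolic planes with bases $u,u'$ and $z,z'$ and of lines spanned by $w_1,\dots,w_{r-4}$. Up to units, $w_i$ equals $(z\wedge w_i)z'$, while $z$ and $z'$ equal $(z\wedge w_1)w_1$ and $(z'\wedge w_1)w_1$. By Stavrova's theorem there is therefore $f\notin\mathfrak m$ such that, over $\Lambda_f[\lambda]$,
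\[
\gamma(\lambda)=\prod_jT\bigl(u_j,\,p_j(\lambda)\eta_jv_j\bigr)
\]
with special triples $(u_j,\eta_j,v_j)$ over $\Lambda_f$ and polynomials $p_j$. Let $\tau_j$ be the product of the first $j-1$ factors. If $\mu$ is a second variable, then
\[
\gamma(\lambda+f^l\mu)\gamma(\lambda)^{-1}=\prod_jT\Bigl(\tau_ju_j,\;\bigl(p_j(\lambda+f^l\mu)-p_j(\lambda)\bigr)(\tau_j\eta_j\tau_j^{-1})\,\tau_jv_j\Bigr).
\]
Each scalar factor on the right is divisible by $f^l$. For large $l$ we may distribute this power among $\tau_ju_j$, $\tau_j\eta_j\tau_j^{-1}$ and $\tau_jv_j$, so that each factor is given by a special triple with entries in $f\Lambda[\lambda,\mu]$. The relations defining these triples, and the displayed identity, then hold over $\Lambda[\lambda,\mu]$, because $f\Lambda\to\Lambda_f$ is injective. By \eqref{eqn:special},
\[
\gamma(\lambda+f^l\mu)\gamma(\lambda)^{-1}\in\mathscr N\qquad\text{for all }\lambda,\mu\in\Lambda .
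\]
As $\mathfrak m$ varies, the elements $f^l$ generate the unit ideal. So we can pass from $\lambda=0$ to $\lambda=1$ in finitely many steps of this kind, and $\gamma(1)\in\mathscr N$.
\end{proof}

As a first application we obtain polynomial substitutes for cut-off functions. Write $\mathrm{rot}(\theta)$ for the rotation through the angle $\theta$ in the first coordinate plane.

\begin{cor}
\label{cor:cutoff}
Assume $X$ is admissible and let $\tau\in A$. There is $h\in G(A)$ with $h\equiv1$ modulo $\tau$ and $h\equiv\mathrm{rot}(\pi)$ modulo $1-\tau$, which is homotopic to $\mathrm{rot}(4\arctan\tau)$ relative to the real zero set of $\tau(1-\tau)$.
\end{cor}

\begin{proof}
Put $s=1+\tau^2$, so that $\mathrm{rot}(2\arctan\tau)\in G(A_s)$. In $\widehat A$ the unit $-\tau^2=1-s$ is a square, and hence so is $-1$. Thus the Witt index over $\Lambda$ is at least $2$, the first coordinate plane is hyperbolic, and $\mathrm{rot}(2\arctan\tau)$ has the form $\delta(a)$. Its square lies in $G(\Lambda)^+$ by Lemma~\ref{lem:frame}. Apply Theorem~\ref{thm:poles} to this square, with $I=(\tau(1-\tau))$.
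\end{proof}

\subsubsection*{Nilpotence}
In the group ring $\Z[R^\times/R^{\times2}]$ write $\pf a=\langle a\rangle-1$. Let $\mathscr W(R)$ be the quotient by the relations $\pf a\pf{1-a}=0$, for $a$ and $1-a$ units. This construction commutes with filtered colimits. The next lemma is the familiar statement about Grothendieck--Witt rings of non-real fields, in the form we need.

\begin{lem}
\label{lem:witt}
If $R$ is local and $-1$ is a sum of squares in $R$, then every $\pf a$ is nilpotent in $\mathscr W(R)$.
\end{lem}

\begin{proof}
Replacing $a$ by $4a$ if necessary, we may assume $1-a$ is a unit. Then $\pf a=\pf{a^{-1}}$ is fixed by $\langle1-a\rangle$ and by $\langle1-a^{-1}\rangle$, hence by $\langle-a\rangle$. So $\pf a^2=\pf a\pf{-1}$, and it suffices to treat $a=-1$.

Write $-1=\sum_{i=1}^lb_i^2$. After a general real rotation of the vector $(b_i)$, all the $b_j$ and all the partial sums $c_j=\sum_{i\le j}b_i^2$ are units. For $j\geq 2$, the defining relation for $c_j/b_j^2$ says that $\pf{c_j}$ is fixed by $\langle-c_{j-1}\rangle$; that is, $\pf{c_j}\pf{-1}=\pf{c_j}\pf{c_{j-1}}$. Since $\pf{c_1}=0$, induction gives $\pf{c_j}\pf{-1}^{j-1}=0$. Take $j=l$.
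\end{proof}

\begin{thm}
\label{thm:nilpotent}
Let $\Lambda$ be any reduced Noetherian $\R$-algebra such that $\Lambda_{\mathfrak p}^r$ contains a unimodular isotropic vector for every prime $\mathfrak p$. Then every finitely generated subgroup of $G(\Lambda)/G(\Lambda)^+$ is nilpotent.
\end{thm}

\begin{proof}
Let $\Gamma\subset G(\Lambda)$ be generated by $g_1,\dots,g_p$, with lower central series $\Gamma_c$, and suppose its image is not nilpotent. Choose an ideal $\mathfrak t$ that is maximal subject to the condition that, for $R=(1+\mathfrak t)^{-1}\Lambda$, the image $\overline\Gamma$ of $\Gamma$ in $G(R)/G(R)^+$ is not nilpotent. Then $\mathfrak t$ lies in some prime $\mathfrak p$. Over $\Lambda_{\mathfrak p}$ there is a frame and $-1$ is a sum of squares. By Lemmas~\ref{lem:frame} and~\ref{lem:witt} we find $f\notin\mathfrak p$, a frame over $\Lambda_f$, units $a_i\in\Lambda_f^\times$ and an integer $q$ such that
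\[
g_i\in\delta(a_i)G(\Lambda_f)^+\qquad\text{and}\qquad\bigl(\pf{a_1},\dots,\pf{a_p}\bigr)^q=0\ \text{ in }\mathscr W(\Lambda_f).
\]
By maximality of $\mathfrak t$, there is $c\ge2$ such that $\Gamma_c$ maps into $G\bigl((1+\mathfrak t+f\Lambda)^{-1}\Lambda\bigr)^+$. We will prove that for every $\gamma\in\Gamma_c$ and all indices $i_1,\dots,i_q$,
\begin{equation}
\label{eqn:iterated}
[g_{i_1},[g_{i_2},\dots,[g_{i_q},\gamma]\dots]]\in G(R)^+ .
\end{equation}
This places $\overline\Gamma_c$ in the $q$-th term of the upper central series of $\overline\Gamma$, which is a contradiction.

{\em Step 1: making $\gamma$ congruent to $1$.} There are $f'\in1+\mathfrak t+f\Lambda$ and $g\in G(R_{f'}[\lambda])$ with $g(0)=1$ and $g(1)=\gamma$. For large $l$, the matrix $g(1)g(1-f'^{\,l}\mu)^{-1}$ lifts to an element $\epsilon(\mu)\in G(R[\mu])$ with $\epsilon(0)=1$. Since $f$ and $f'$ are comaximal in $R$, for each $k$ there is $\mu_k\in R$ with $1-f'^{\,l}\mu_k\in f^kR$. Then $\epsilon(\mu_k)^{-1}\gamma\in G(R,f^k)$.

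To treat all $k$ at once, let $\mathscr R$ be the ring of sequences in $R$ modulo those that are eventually zero, and put $\mathfrak f=\bigcap_kf^k\mathscr R$. With $\mu=(\mu_k)\in\mathscr R$ we obtain
\[
y=\epsilon(\mu)^{-1}\gamma\in P:=G(\mathscr R,\mathfrak f),\qquad \epsilon(\mu)\in G(\mathscr R)^+ .
\]

{\em Step 2: a module containing $y$.} The ring $\mathscr R$ is reduced, so multiplication by $f$ is injective on $f\mathscr R$ and therefore bijective on $\mathfrak f$. Thus $\mathfrak f$ is also an ideal of $\mathscr R_f$, and $P=G(\mathscr R_f,\mathfrak f)$. Let $P^+\subset P\cap G(\mathscr R)^+$ be the set of values at $\lambda=1$ of elements of $G(\mathscr R_f[\lambda],\lambda\mathfrak f[\lambda])$. The group $G(\mathscr R_f)$ normalizes $P$ and $P^+$. Its subgroup $G(\mathscr R_f)^+$ acts trivially on $P/P^+$, as one sees from the homotopies $[\sigma(\lambda),z]$ with $\sigma(0)=1$ and $z\in P$.

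The $\delta(a_i)$ commute and $c\ge2$, so $\gamma\in G(\Lambda_f)^+$. Hence $y\in G(\mathscr R_f)^+$, and the class of $y$ lies in the center $M$ of $P/P^+$. By Lemma~\ref{lem:frame}, conjugation by the $\delta(a)$ makes $M$ a module over $\Z[\Lambda_f^\times/\Lambda_f^{\times2}]$. On this module the operation $[g_i,-]$ is multiplication by $\pf{a_i}$.

{\em Step 3: the Steinberg relation.} Modulo $(1-\lambda)^5$, the element $\lambda$ is the square of a unit, so $\delta(\lambda)$ is a product of transvections. Lifting them, we obtain $D(\lambda)\in\delta(\lambda)E(\Lambda_f[\lambda])$ with
\[
D(\lambda)-1\in\lambda^{-1}(1-\lambda)^5\Mat_r(\Lambda_f[\lambda]).
\]
For $z\in P$ put $z_1=[D(1-\lambda),z]$ and $z_2=[D(\lambda),z_1]$. Two applications of \eqref{eqn:comm} give
\[
z_1-1\in\lambda^5(1-\lambda)^{-2}\Mat_r(\mathfrak f[\lambda]),\qquad z_2-1\in\lambda^3(1-\lambda)\Mat_r(\mathfrak f[\lambda]).
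\]
If $a$ and $1-a$ are units of $\Lambda_f$, the homotopy $z_2(a\lambda)$ shows that $z_2(a)\in P^+$. Since $D(a)$ and $D(1-a)$ act on $P/P^+$ as $\delta(a)$ and $\delta(1-a)$ do, $\pf a\pf{1-a}$ annihilates $M$.

So $M$ is a $\mathscr W(\Lambda_f)$-module. It follows that the commutator \eqref{eqn:iterated}, with $y$ in place of $\gamma$, lies in $P^+$. The commutator \eqref{eqn:iterated} itself therefore lies in $G(\mathscr R)^+$. A homotopy witnessing this involves finitely many coefficients and equations. Its $k$-th component, for large $k$, is the required homotopy over $R$.
\end{proof}

\subsection{Building real polynomial maps}
\label{ss:maps}
From now on $N\ge4$ is a power of $2$.

\subsubsection*{From complex to real coefficients}
The space $S^k(\cplx)$ deformation retracts onto $S^k$ by $a+ib\mapsto a/|a|$. Thus a morphism $\phi=a+ib\colon X_\cplx\to S^k_\cplx$, with $a,b\in A^{k+1}$, represents the map $\phi_0=a/|a|\colon X\to S^k$.

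\begin{thm}
\label{thm:norm}
Let $r$ be even with $N<r<2N$, and let $X$ be a product of spheres of positive dimension less than $2N$. For any morphism $\phi\colon X_\cplx\to S^{r-1}_\cplx$ and all large $j$, the map $\psi^j\circ\phi_0$ is homotopic to a real polynomial map.
\end{thm}

\begin{proof}
The variety $X$ is admissible by Proposition~\ref{prop:nonconstant}. We have $\langle a,b\rangle=0$, and $s:=|a|^2=1+|b|^2$ has no real zeros. Form $\widehat A$ and $\Lambda$ with respect to $s$. Since $-|b|^2=1-s$ is the square of a unit of $\widehat A$, the element $-1$ is a sum of $r$ squares in $\Lambda$. Over any field to which $\Lambda$ maps, the sum of $2N$ squares is therefore an isotropic Pfister form, and so is hyperbolic \cite[Chapter X, \S1]{Lam}. Its subform of rank $r$ has Witt index at least $r-N\ge2$. Hence Theorem~\ref{thm:poles} applies, and by Panin's theorem so does Theorem~\ref{thm:nilpotent}.

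Put $\kappa=\rho_a\rho_b\in G(\Lambda)$ and $\chi=\rho_b\rho_{e_1}\in G(\widehat A)$. Then $\kappa^2=1$, because $a$ and $b$ are orthogonal. The subgroup of $G(\Lambda)/G(\Lambda)^+$ generated by $\kappa$ and $\chi$ is nilpotent. In any nilpotent group generated by such a pair, $(\kappa\chi)^{2^j}=\chi^{2^j}$ for all large $j$. To see this, use induction on the order of the $2$-primary torsion subgroup, which is finite and normal. If it is trivial, then $\kappa=1$. Otherwise it contains a central element of order $2$; the identity holds modulo that element, and hence holds exactly after squaring.

We conclude that $g=(\rho_a\rho_{e_1})^{2^j}\in G(A_s)$ maps into $G(\Lambda)^+G(\widehat A)$ for large $j$. By Theorem~\ref{thm:poles}, $g$ is homotopic to some $h\in G(A)$. So $he_1$ is a polynomial map homotopic to $ge_1=\psi^{j+1}\circ\phi_0$.
\end{proof}

The complex morphisms to which we apply this result come from the following theorem.

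\begin{thm}[{Asok--Bachmann--Hopkins \cite[Theorem 3]{ABH26}}]
\label{thm:ABH}
Every element of $\pi_n(S^m)$ is represented by a pointed morphism $S^n_\cplx\to S^m_\cplx$.
\end{thm}

These two results suffice for odd-dimensional targets. We reach even-dimensional targets through the Hopf construction, which requires maps defined on a product of two spheres.

\subsubsection*{Maps from a product of two spheres}
Given $\mu\colon S^a\times S^b\to S^k$ and $\beta\in\pi_{a+b}(S^k)$, write $\mu\oplus\beta$ for the result of altering $\mu$ by $\beta$ on a small disc, and write $\ast$ for a constant map. Suppose $k$ is odd, $\beta$ has odd order, and $v\simeq v'\oplus\beta$. Then for every $\mu$,
\begin{equation}
\label{eqn:twist}
\rho_v\rho_{v'}\mu\simeq\mu\oplus2\beta .
\end{equation}
Indeed, we may arrange that $v'=\mu=e_1$ on a disc and $v=v'$ outside it. The left side is then $\mu$ outside the disc and $\psi\circ v$ inside.

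\begin{lem}
\label{lem:product}
Let $r$ be even with $N<r<2N$, let $1\le a,b<2N$ with $a$ odd, and let $\beta\in\pi_{a+b}(S^{r-1})$ have odd order. Then $\ast\oplus\beta$ is homotopic to a polynomial map $S^a\times S^b\to S^{r-1}$.
\end{lem}

\begin{proof}
The quadric $S^k_\cplx$ has the $\aone$-homotopy type of $\Sigma^{\lfloor k/2\rfloor}\gm{\lceil k/2\rceil}$ \cite[Theorem 2]{ADF}. Since $a$ is odd, $S^{a+b+1}_\cplx\simeq\Sigma(S^a_\cplx\wedge S^b_\cplx)$. Represent the suspension $E\beta$ by Theorem~\ref{thm:ABH} and pass to the adjoint. Composing with the connecting map of the $\aone$-fiber sequence $\SO_r\to\SO_{r+1}\to S^r_\cplx$ over $\cplx$ (see \cite{AHW}), we obtain
\[
S^a_\cplx\times S^b_\cplx\longrightarrow S^a_\cplx\wedge S^b_\cplx\longrightarrow\Omega S^r_\cplx\longrightarrow\SO_r\longrightarrow S^{r-1}_\cplx .
\]
Every $\aone$-homotopy class from a smooth affine variety to $S^{r-1}_\cplx$ contains a morphism \cite[Theorem 4.2.1]{AHW}; let $\phi$ be such a morphism for this composite. In topology, $S^{r-1}\to\Omega S^r\to\SO_r\to S^{r-1}$ has degree $\pm2$, the Euler characteristic of $S^r$ up to sign. So $\phi_0\simeq\ast\oplus(\pm2\beta)$. By Theorem~\ref{thm:norm}, $\ast\oplus(\pm2^j\beta)$ has a polynomial representative for all large $j$. Choose $j$ with $2^j\beta=\beta$, and correct the sign by a reflection of $S^a$.
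\end{proof}

The lemma excludes the target $S^{N-1}$, which we reach by a double suspension.

\begin{lem}
\label{lem:pair}
Let $m$ be even with $N\le m<n<2N$, and put $W=S^{N-1}\times S^{n-N}$. For every $\beta\in\pi_{n-1}(S^{m-1})$ of odd order there are polynomial maps $v,v'\colon W\to S^{m-1}$ with $v\simeq v'\oplus\beta$.
\end{lem}

\begin{proof}
If $m>N$, take $v'$ constant and apply Lemma~\ref{lem:product}. If $m=N=4$, then $\beta=0$ unless $n=7$. In that case take $v'$ constant and $v$ a power of the commutator map of the unit quaternions, whose class generates $\pi_6(S^3)$ \cite{Bott}.

Suppose $m=N\ge8$. For odd $k$ and an odd prime $p$, the double suspension $E^2\colon\pi_i(S^k)\to\pi_{i+2}(S^{k+2})$ is bijective on $p$-primary parts when $i<p(k+1)-3$ \cite{Serre}. As $n-3\le2N-4<3(N-2)-3$, we can write $\beta=4E^2\beta'$ with $\beta'\in\pi_{n-3}(S^{N-3})$ of odd order. Lemma~\ref{lem:product}, with $N/2$ in place of $N$ and $r=N-2$, gives a polynomial map $v''\colon S^{N-3}\times S^{n-N}\to S^{N-3}$ homotopic to $\ast\oplus\beta'$.

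Write points of $S^{N-1}$ as $(x,z)\in\R^{N-2}\times\cplx$, put $t=|x|^2$, and define
\[
\mu(x,w)=\rho_{v''(\psi(x),w)}\,\rho_{e_1}x,\qquad v(x,z,w)=\bigl(t^k\mu(x,w),\,Q_k(t)z\bigr).
\]
For large $k$ the map $v$ is polynomial, and by \eqref{eqn:pell} it takes values in $S^{N-1}$. On $S^{N-3}\times S^{n-N}$ we have $v''\circ(\psi\times1)\simeq\ast\oplus2\beta'$, so $\mu\simeq\mathrm{pr}_1\oplus4\beta'$ by \eqref{eqn:twist}. Since $Q_k$ has no real zeros, $v$ is homotopic to the family, parametrized by $w$, of joins of $\mu(-,w)$ with the identity of $S^1$. This is the family of double suspensions, so $v\simeq\mathrm{pr}_1\oplus(\pm4E^2\beta')$. Take $v'=\mathrm{pr}_1$, and change the sign of $\beta'$ if necessary.
\end{proof}

\subsubsection*{A polynomial Hopf construction}
Let $H(\mu)\in\pi_{a+b+1}(S^{k+1})$ be the Hopf construction on $\mu\colon S^a\times S^b\to S^k$. Recall that $H(\ast)=0$ and $H(\mu\oplus\beta)=H(\mu)\pm E\beta$. If $a=b=k$ and $\mu$ has bidegree $(d_1,d_2)$, then $H(\mu)$ has Hopf invariant $\pm d_1d_2$; see \cite[Chapter XI]{Whitehead}.

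\begin{prop}
\label{prop:hopf}
Let $N\le m<n<2N$ and $W=S^{N-1}\times S^{n-N}$. If $v_1,\dots,v_p\colon W\to S^{m-1}$ are polynomial and $\mu=\rho_{v_1}\cdots\rho_{v_p}e_1$, then $2H(\mu)\in\pi_n(S^m)$ is polynomial.
\end{prop}

\begin{proof}
Take $X=S^n$, with coordinates $(x,w)\in\R^N\times\R^{n-N+1}$, and put $t=|x|^2$. Extend $v_i$ to a polynomial map $\tilde v_i\colon S^{N-1}\times\R^{n-N+1}\to\R^m$, so that $|\tilde v_i|^2=1+(|w|^2-1)F_i$ for a polynomial $F_i$. Let $P_k(t)$ be the Taylor polynomial of $(1-t)^{-1/2}$ modulo $t^k$, and put
\[
\hat v_i=\tilde v_i\bigl(\psi(x),P_k(t)w\bigr)\in A[t^{-1}]^m .
\]
We have $|P_k(t)w|^2-1\in t^kA$, whereas the power of $t$ in the denominator of $F_i(\psi(x),P_k(t)w)$ is bounded independently of $k$. Fix $k\geq 1$ so large that every $|\hat v_i|^2$ lies in $1+tA$, and let $d$ be their product. The orthogonal matrix $y=\rho_{\hat v_1}\cdots\rho_{\hat v_p}$ then has entries in $(t^ld)^{-1}A$ for some $l\ge1$.

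Choose $\tau\in dA$ with $1-\tau\in t^lA$. By Proposition~\ref{prop:nonconstant}, $X$ is admissible for $r=m+1$. Let $u=(u_0,u')\in A\times A^m$ be the first column of the matrix provided by Corollary~\ref{cor:cutoff}. Then $u'$ is divisible by $\tau(1-\tau)$, and hence by $t^ld$. So
\[
f=(u_0,\,yu')
\]
is a polynomial map $S^n\to S^m$.

It remains to identify its homotopy class. Let $Z$ be the real zero set of $td$. Since $y$ is continuous and orthogonal off $Z$, any homotopy of $u$ relative to $Z$ induces a homotopy of $f$. We may thus replace $u$ by $(\cos\theta,\sin\theta\,e_1)$, where $\theta=4\arctan\tau$. This function equals $\pi$ where $t=0$ and equals $0$ where $d=0$. Choose $0<\varepsilon<1$ so small that on the region $0<t\le\varepsilon$ we have $d\ne0$ and
\[
\bigl|\hat v_i-v_i(\psi(x),w/|w|)\bigr|<1\qquad\text{for all } i .
\]
A linear homotopy relative to $Z$ replaces $\theta$ by $\pi\max(0,1-t/\varepsilon)$. The map is now constant where $t\ge\varepsilon$, and on the remaining region we may deform $\hat v_i$ linearly to $v_i(\psi(x),w/|w|)$. Up to orientation, the result is the Hopf construction on $\mu\circ(\psi\times1)$. Since $\psi$ has degree $2$ on $S^{N-1}$, the class of $f$ is $\pm2H(\mu)$. The sign can be changed by a reflection of $S^n$.
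\end{proof}

\subsubsection*{Wood's problem at odd primes}
We can now prove Theorem~\ref{intro:main}.

\begin{thm}
\label{thm:main}
Suppose $n>m\ge1$ and $(m,n]$ contains no power of $2$. Every element of odd order in $\pi_n(S^m)$ is polynomial. For every $\alpha\in\pi_n(S^m)$, the class $2^j\alpha$ is polynomial for all large $j$.
\end{thm}

\begin{proof}
The hypothesis says that $N\le m<n<2N$ for some power of two $N$. If $N<4$, then $(m,n)=(2,3)$, and every class is represented by the Hopf map composed with a power map of the unit quaternions. So assume $N\ge4$.

Suppose $m$ is odd and $\alpha$ has odd order. Then $N<m+1<2N$. By Theorems~\ref{thm:ABH} and~\ref{thm:norm}, $2^j\alpha$ is polynomial for all large $j$, and we may choose such a $j$ with $2^j\alpha=\alpha$.

Suppose $m$ is even. Since $n\le2m-1$, suspension maps the finite group $\pi_{n-1}(S^{m-1})$ onto the torsion subgroup of $\pi_n(S^m)$. Let $\mu$ be as in Proposition~\ref{prop:hopf}, let $\beta\in\pi_{n-1}(S^{m-1})$ have odd order, and choose $v,v'$ as in Lemma~\ref{lem:pair}. Applying Proposition~\ref{prop:hopf} to $\rho_v\rho_{v'}\mu$ and using \eqref{eqn:twist}, we find that $2H(\mu)\pm4E\beta$ is polynomial. Therefore
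\begin{equation}
\label{eqn:coset}
2H(\mu)+\alpha'\ \text{ is polynomial for every $\alpha'\in\pi_n(S^m)$ of odd order.}
\end{equation}
Taking $\mu$ constant proves the first assertion.

If $\pi_n(S^m)$ is finite, the second assertion follows from the first. Otherwise $m=N$ and $n=2N-1$. For $k\in\Z$, the map $\mu(x,w)=(\rho_x\rho_{e_1})(\rho_w\rho_{e_1})^ke_1$ has bidegree $(2,2k)$, so $2H(\mu)$ has Hopf invariant $\pm8k$. Choose $k$ so that $8\alpha-2H(\mu)$ is torsion. By \eqref{eqn:coset}, some polynomial class differs from $8\alpha$ by an element of $2$-power order. Precomposing it with $\psi^j\colon S^n\to S^n$ yields $2^{j+3}\alpha$ for all large $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:stable}]
The condition is necessary by Wood's theorem. If it holds, then $j\le m-1$, so by Freudenthal's theorem the stable class comes from some $\alpha\in\pi_{m+j}(S^m)$. The classes $2^i\alpha$ are polynomial for all large $i$, and infinitely many of them stabilize to the given class.
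\end{proof}

\begin{rem}
\label{rem:freudenthal}
If $m$ is not a power of $2$, Theorem~\ref{thm:ABH} can be replaced by the ${\mathbb P}^1$-Freudenthal theorem. In this case we only need to realize classes of odd order by maps $\Sigma^i\gm{w}\to S^{r-1}_\cplx$, where $r\ge N+2$ is $m$ or $m+1$, $w=\lceil n/2\rceil$, and $i\le N-1\le r-3$. By \cite[Theorem 1]{ABH23}, the fiber of the ${\mathbb P}^1$-suspension map of $S^{r-1}_\cplx$ is $(r-3)$-connective for every even $r\geq 6$. So these maps surject onto the motivic stable group of stem $j=n-m$ and weight $w-r/2\le(j+1)/2$.

In these weights complex realization hits all $p$-torsion, for every odd prime $p$. After $p$-completion this follows from \cite{Pstragowski}: the motivic group is finite, and its image contains every class of Adams--Novikov filtration at least $1$. Moreover, $p$-torsion classes lift along $p$-completion, whose fiber has uniquely $p$-divisible homotopy groups.
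\end{rem}

\end{document}
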